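\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand{\g}{\mathfrak g}
\newcommand{\tg}{\mathfrak t}
\newcommand{\ot}{\otimes}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\U}{\mathcal U}
\newcommand{\R}{\mathcal R}
\newcommand{\Col}{\mathcal C}
\newcommand{\Q}{\mathcal Q}
\newcommand{\St}{\mathrm{St}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ptr}{\operatorname{ptr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\done}{\hfill$\square$\medskip}

\begin{document}

\title{Global holonomy $R$-matrices for quantized universal enveloping
algebras at roots of 1 and invariants of links with flat connections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
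For every simple Lie algebra we construct holonomy $R$-matrices that are
holomorphic on the whole space of crossings and satisfy the holonomy
Yang-Baxter equation exactly. The root of 1 has odd order, prime to 3 in type
$G_2$. We obtain invariants, free of phase ambiguity, of links with an arbitrary
flat connection in the complement.
\end{abstract}

\section{Introduction}

Kashaev and Reshetikhin showed in \cite{KR1} that solutions of the holonomy
Yang-Baxter equation lead to invariants of tangles with flat $G$-connections.
In \cite{KR2}, building on \cite{WX,Re,Ga}, they found a solution for each
simple Lie algebra. It is defined for generic representations over a formal
neighborhood of $1\in G$.

Global solutions have since been found in rank one \cite{KR3}. Blanchet, Geer,
Patureau-Mirand and Reshetikhin \cite{BGPR} obtained link invariants for $SL_2$
that are defined up to a root of 1. McPhail-Snyder and Reshetikhin \cite{MR,M}
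removed this ambiguity, using explicit formulas in terms of quantum
dilogarithms. We know of no earlier global solution for cyclic representations
in higher rank.

Here we construct a global and exact solution for every simple Lie algebra,
with no genericity assumption on the holonomies (Theorem \ref{main}). It gives
a numerical invariant of links with any flat $G$-connection, once a flag and a
logarithm of the meridian are chosen on each component (Theorem \ref{links}).
The value of a string knot depends only on its closure, as was expected in
\cite{KR2}. The representations form a holomorphic vector bundle, and we show
that such a bundle can be neither trivial nor algebraic.

Two ideas come from rank one. The use of Schur's lemma and of a generic gauge is
from \cite{KR3,BGPR}. The principle that the determinant of the braiding should
be normalized by classical Chern-Simons theory is from \cite{MR,M}. In place of
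explicit formulas we use the topology of the space of parameters.

In section 2 we specialize conjugation by the universal $R$-matrix to a root of
1. Section 3 introduces the parameters and local families of representations,
and section 4 studies the geometry of the parameter space. The $R$-matrices are
constructed in section 5 and the invariants in section 6.

\section{Quantized universal enveloping algebras at roots of 1}

Let $G$ be the simply connected complex group with simple Lie algebra $\g$ of
rank $r$. Fix opposite Borel subgroups $B_\pm=TN_\pm$. Let $\tg$ be the Lie
algebra of $T$, $W$ the Weyl group, $P$ the weight lattice, $\Lambda=\pi_1(T)$
the coroot lattice and $\rho$ the half sum of the set $\Delta_+$ of positive
roots. Short roots have $(\alpha,\alpha)=2$. Put $d_i=(\alpha_i,\alpha_i)/2$ and
$d_0=\max d_i$.

Throughout, $\ell\geq3$ is odd and prime to $d_0$, $\e$ is a primitive
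$\ell$-th root of 1, and $n=\ell^{|\Delta_+|}$.

\subsection{The algebra $\U$ and $L$-operators}

Let $A$ be the local ring of $\C[q]$ at $q=\e$. Let $\U_A$ be the
$A$-subalgebra of $U_q(\g)$ generated by $E_i$, $F_i$ and $K_\mu$, $\mu\in P$.
With $K_i=K_{\alpha_i}$, the comultiplication is
\[
\Delta K_\mu=K_\mu\ot K_\mu,\quad \Delta E_i=E_i\ot1+K_i\ot E_i,\quad
\Delta F_i=F_i\ot K_i^{-1}+1\ot F_i .
\]
The De Concini-Kac algebra is $\U=\U_A/(q-\e)$. It is denoted $\U^P_\e(\g)$ in
\cite{KR2}. The universal $R$-matrix is an ordered product over the positive
roots (see \cite{Ja}),
\begin{equation}\label{univ}
R=q^{(\cdot,\cdot)}\prod_{\beta}\sum_{j\geq0}q_\beta^{j(j-1)/2}
\frac{(q_\beta-q_\beta^{-1})^j}{[j]_{q_\beta}!}\,F_\beta^j\ot E_\beta^j .
\end{equation}

By a {\it test module} $Y$ we mean a Weyl module of Lusztig's divided power
algebra over $A$, or a nonzero quotient of its specialization at $\e$. The
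factorial in (\ref{univ}) can be placed in either tensor factor. Hence
\[
L^+=(\mathrm{id}\ot\pi_Y)(R),\qquad L^-=(\pi_Y\ot\mathrm{id})(R^{-1}),\qquad
M=L^+(L^-)^{-1}
\]
are matrices on $Y$ with entries in $\U_A$, respectively in $\U$. The matrix
$L^+$ is upper triangular, $L^-$ is lower triangular, and their diagonal entries
in weight $\nu$ are $K_{\pm\nu}$.

If $\nu$ is the lowest weight of $Y$, the corresponding diagonal entry of $M$ is
$K_{2\nu}$. We call it the {\it corner entry}. For $\nu=-\rho$ the entries
connecting the weights $\nu$ and $\nu+\alpha_i$ are unit multiples of
$K_{-2\rho}E_i$ and $K_{-2\rho}F_iK_i$.

Let $\mathsf P$ be the flip and let $\R$ be conjugation by $R^{-1}\mathsf P$.
For generic $q$ this makes sense on tensor products of finite-dimensional
modules, where $\U_A\ot\U_A$ acts faithfully. A subscript on $L^\pm$ or $M$
shows the tensor factor containing the entries. Quasitriangularity and the
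Yang-Baxter equation give $\Delta L^\pm=L_1^\pm L_2^\pm$ and
\begin{equation}\label{RLL}
\R(L_1^+L_2^+)=L_1^+L_2^+,\quad \R(L_1^-L_2^-)=L_1^-L_2^-,\quad
\R(L_1^-L_2^+)=L_1^+L_2^- .
\end{equation}
Consequently
\begin{equation}\label{RM}
\R(M_1)=L_1^+M_2(L_1^+)^{-1},\qquad \R\big(L_1^-M_2(L_1^-)^{-1}\big)=M_1 .
\end{equation}

The Steinberg module $\St$ is the test module at $\e$ with highest weight
$(\ell-1)\rho$. Its weights lie in the root lattice, and it is a simple
$\U$-module of dimension $n$.

\subsection{The center}

Let $G^*$ be the group of pairs $x=(x_+,x_-)\in B_+\times B_-$ whose
$T$-components are mutually inverse. The map $I(x)=x_+x_-^{-1}$ is a covering of
the big cell $G^0=B_+B_-$ with group $\Gamma=\{\sigma\in T\mid\sigma^2=1\}$.

Let $Z_0\subset\U$ be the central Hopf subalgebra generated by $E_\beta^\ell$,
$F_\beta^\ell$, $K_\mu^\ell$. Suppose $Y$ is the pullback of a simple $G$-module
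under the quantum Frobenius map \cite{Lu}. Then only the terms with $\ell\mid j$
survive in (\ref{univ}), and each sum becomes an ordinary exponential. So
$L^\pm$ have entries in $Z_0$, and we obtain the usual isomorphism of groups
$\operatorname{Spec}Z_0=G^*$, under which $L^\pm$ take the values $x_\pm$. Let
$\U_x$ be the quotient of $\U$ by the maximal ideal of $x$.

Let $Z_1$ be the span of the central elements $z_Y=\tr_Y(K_{2\rho}M)$. On a
highest weight vector with $K_\mu v=\mu(\lambda)v$, $\lambda\in T$, the element
$z_Y$ acts by the character value $\mathrm{ch}_Y(\lambda^2\e^{2\rho})$. Here
$\e^{2\rho}\in T$ is given by $\mu\mapsto\e^{(2\rho,\mu)}$. The following is
known \cite{DKP1,DKP2,BG}.

\begin{prop}\label{center}
\begin{enumerate}
\item $\U$ is a free $Z_0$-module of rank $\ell^{\dim\g}$.
\item The center is $Z_0\ot_{Z_0\cap Z_1}Z_1$. Its points are the pairs
$(x,t)\in G^*\times T/W$ such that $t^\ell$ is conjugate to the semisimple part
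of $I(x)$. At such a point $z_Y=\mathrm{ch}_Y(t)$.
\item Over the points where $I(x)$ is regular (not necessarily semisimple), $\U$
is an Azumaya algebra of degree $n$.
\end{enumerate}
\end{prop}

\subsection{The braiding isomorphism}

A {\it crossing} is a quadruple $(x,y;y',x')$ of elements of $G^*$ with
\[
xy=y'x',\qquad x_-y_+=y'_+x'_- .
\]
Given the first equation, the second is equivalent to either of
\begin{equation}\label{cross}
I(y')=x_-I(y)x_-^{-1},\qquad I(x')=(y'_+)^{-1}I(x)y'_+ .
\end{equation}
Thus $y'$ and $x'$ are the elements $x_L(x,y)$ and $x_R(x,y)$ of \cite{KR2}. The
next statement is a form of the results of \cite{Re,Ga} that holds at every
crossing.

\begin{prop}\label{iso}
For each crossing there is a unique algebra isomorphism
$\R:\U_x\ot\U_y\to\U_{y'}\ot\U_{x'}$ satisfying (\ref{RLL}). It depends
regularly on the crossing, fixes $\Delta(a)$ for $a\in\U$, and exchanges $z\ot1$
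and $1\ot z$ for $z\in Z_1$. Moreover
$\R_{12}\R_{23}\R_{12}=\R_{23}\R_{12}\R_{23}$ whenever the two sides have the
same source and target.
\end{prop}

Proof. Since $\ell$ is odd and $K_\mu^\ell$ is a scalar in $\U_x$, the entries
of $M$ listed above generate $\U_x$. We have
$M_1=(L_1^+L_2^+)(L_1^-L_2^+)^{-1}$. By induction on $k$, the entries of the
products $L_1^-\cdots L_j^-L_{j+1}^+\cdots L_k^+$, $0\leq j\leq k$, therefore
generate $\U_{x_1}\ot\dots\ot\U_{x_k}$. For $k=2$ this gives uniqueness. For
$k=3$ it gives the braid relation, because both sides reverse the sequence of
signs in such a product.

For existence, let $\Gamma$ act on $\U_A\ot\U_A$ by
$L_1^\pm\mapsto L_1^\pm\sigma$, $L_2^\pm\mapsto\sigma L_2^\pm$. This is twisting
by the one-dimensional module $\C_\sigma$, on the right in the first factor and
on the left in the second. The invariant subalgebra $\mathcal E$ is generated by
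\begin{gather*}
K_{2\mu}\ot1,\qquad E_i\ot1,\qquad F_iK_i\ot1,\qquad K_\mu\ot K_\mu,\\
K_i\ot E_i=\Delta E_i-E_i\ot1,\qquad
K_i\ot F_iK_i=\Delta(F_iK_i)-F_iK_i\ot1 .
\end{gather*}
Let $\mathcal B=\{a\in\mathcal E\mid\R(a)\in\U_A\ot\U_A\}$. This subalgebra
contains $\Delta\U_A$, $z_Y\ot1$, $1\ot z_Y$, and the entries of the arguments
of $\R$ in (\ref{RLL}) and (\ref{RM}), for all Weyl modules $Y$. In particular
it contains $s=K_{-2\rho}\ot1$. Each generator of $\mathcal E$ commutes with $s$
up to a power of $q$, and lies in $\mathcal B$ after multiplication by a power
of $s$. So $\mathcal E=\bigcup_js^{-j}\mathcal B$, that is, $\mathcal E$ is the
ring of left fractions of $\mathcal B$ with respect to the powers of $s$.

Let $\psi:\mathcal B\to\U_{y'}\ot\U_{x'}$ be induced by $\R$. For a Frobenius
pullback $Y$, formulas (\ref{RM}) and (\ref{cross}) give $\psi(M_1)=I(x)$. Take
$Y$ with lowest weight $-\ell\rho$. Then $\psi(s^\ell)$ is the corner entry of
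$I(x)$, which is nonzero because $I(x)\in G^0$. So $\psi(s)$ is invertible, and
$\psi$ extends to $\mathcal E$ by $\psi(s^{-j}a)=\psi(s)^{-j}\psi(a)$. This
formula is regular in the crossing.

The action of $\Gamma$ on $G^*\times G^*$ is free, with quotient map
$(x,y)\mapsto(I(x),xy)$. Hence $\U_x\ot\U_y$ is the fiber of
$\mathcal E/(q-\e)$ at $(I(x),xy)$. We have seen that $\psi$ gives the first
coordinate the value $I(x)$, and it evaluates $\Delta Z_0$ at $y'x'=xy$. So
$\psi$ factors through $\U_x\ot\U_y$. Its image contains $\Delta\U$ and, by
(\ref{RM}), the entries of $M_1$. It is therefore surjective, and bijective by
dimension. The remaining properties are inherited from generic $q$. \done

\section{Families of representations of $\U$}

\subsection{Colors}\label{colors}

Let $f_\pm$ be the points of the flag variety fixed by $B_\pm$. Put
$\hat X=G\times\tg\times N_+$, and for $(h,m,v)\in\hat X$ write
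\[
b=e^mv,\qquad g=hbh^{-1},\qquad f=hf_+ .
\]
The group $G$ acts by left multiplication on $h$. The group $B_+$ acts on the
right by $(h,b)a=(ha,a^{-1}ba)$. Both actions fix $m$. A point of $X=\hat X/B_+$
is a triple $p=(g,f,m)$: an element of $G$, a flag fixed by it, and a logarithm
of its eigenvalues on that flag.

Let $X^0$ and $\hat X^0$ be the subsets where $g\in G^0$. The spaces of
{\it colors} and {\it framed colors} are their $\Gamma$-coverings
\[
\Col=G^*\times_GX,\qquad \hat\Col=G^*\times_G\hat X .
\]
We denote a color by the same letter $x$ as its component in $G^*$, and write
$p_x$ for its other component. A color is {\it regular} if $g$ is regular, and
{\it trivial} if $x=1$ and $m=0$. The non-regular colors have codimension at
least 2. Indeed, every coset $tN_+$ contains regular elements, and for $t$
outside a hypersurface it consists of them.

A {\it crossing of colors} is a quadruple of colors with
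\[
xy=y'x',\qquad p_{y'}=x_-p_y,\qquad p_{x'}=(y'_+)^{-1}p_x .
\]
Let $\Col_2$ be the manifold of these, and $\hat\Col_2$ its framed version.
Since $I(xy)=I(x)I(y')$, the map $(p_x,p_{y'})$ makes $\hat\Col_2$ a
$\Gamma^3$-covering of
\[
\hat X_2=\{(p_1,p_2)\in\hat X\times\hat X\mid g_1,\ g_2,\ g_1g_2\in G^0\}.
\]

We recall the relation with diagrams \cite{KR1,BGPR}. An {\it $X$-coloring} of
an oriented tangle diagram assigns points of $X$ to its edges. At an upward
crossing whose overpass comes from the lower right, the lower pair $(p_1,p_2)$
and the upper pair $(p_2,g_2^{-1}p_1)$ must be related as written. For the
opposite crossing, lower and upper are exchanged.

Assign $u=1$ to the leftmost region. Assign elements of $G$ to the other regions
by the rule $u_r=u_lg$, where $l$ and $r$ lie to the left and right of an
oriented edge with point $p=(g,f,m)$. The coloring is {\it admissible} if every
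$u$ lies in $G^0$. In that case choose a {\it lift} $a\in I^{-1}(u)$ for each
region, with $a=1$ for the leftmost one. Give each edge the color
\[
x=a_l^{-1}a_r,\qquad p_x=(a_l)_-^{-1}p .
\]
Substitution shows that the four colors at each double point form a crossing.
The same applies to $\hat X$.

Let $\Col_3$ be the manifold of admissible colorings, with lifts, of the two
sides of the braid relation, agreeing on the boundary. Its framed version
$\hat\Col_3$ is a $\Gamma^7$-covering of the set $\hat X_3$ of triples in
$\hat X$ for which
\begin{equation}\label{seven}
g_1,\quad g_2,\quad g_3,\quad g_1g_2,\quad g_1g_3,\quad g_2g_3,\quad g_1g_2g_3
\end{equation}
lie in $G^0$. The inner regions of the two sides carry $g_2$ and $g_1g_3$.

\subsection{Standard families}

A {\it standard family} is a holomorphic bundle of $n$-dimensional $\U$-modules
whose fiber at a color $x$ has central character $(x,e^{m/\ell})$. Every central
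character arises from some color. By Proposition \ref{center}, the fiber at a
regular color is simple and unique up to isomorphism. The fiber at a trivial
color is $\St$, since a simple module of the maximal dimension $n$ is the only
simple module with its central character.

\begin{lemma}\label{schur}
Let $V,V'$ be holomorphic families of modules over a finitely generated algebra,
parametrized by a manifold. Suppose that their fibers are simple and isomorphic
outside an analytic set of codimension at least 2. Then the holomorphic
intertwiners $V\to V'$ are the sections of a line bundle, and its nonzero
elements are invertible maps.
\end{lemma}

Proof. The intertwiners solve a linear system with holomorphic coefficients and
generic corank one. Near any point choose a nonzero holomorphic solution $c$
with coprime entries. It is nonzero outside codimension 2, so by Schur's lemma
$\det c\neq0$ outside codimension 2. Hence $\det c$ has no zeros. For any other
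solution $c'$, the operator $c^{-1}c'$ is scalar on a dense set, and therefore
everywhere. \done

\begin{prop}\label{local}
A standard family exists near every point of $\Col$. The projectivizations of
these families glue to a bundle $\PP$ of projective spaces, and $\PP$ descends
to $X^0$.
\end{prop}

Proof. If $f=f_+$, then $x_-\in T$ and $E_\beta^\ell=0$ in $\U_x$. There is a
unique $\lambda\in T$ such that $\lambda^\ell$ is the $T$-component of $x_+$ and
$\lambda^2\e^{2\rho}=e^{m/\ell}$. The $\U_x$-modules induced from the highest
weight $\lambda$ form a standard family over the locus $f=f_+$.

Next consider a holomorphic family of crossings in which one strand is regular.
We claim that a standard family on one end of the other strand gives, locally,
one on its other end. Say $x,x'$ are regular and $V_y$ is given. Azumaya
algebras split locally, so $V_x$ and $V_{x'}$ exist. Through $\R$, the algebra
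$\U_{y'}\ot\U_{x'}$ acts on $V_x\ot V_y$, and its second factor acts through
$\mathrm{End}(V_{x'})$. So $V_x\ot V_y=V'\ot V_{x'}$, and $V'$ is standard for
$y'$ by Proposition \ref{iso}. The other cases are the same.

It follows that standard families can be carried between $p$ and $a_\pm p$, with
any lifts to $\Col$. Here both points must lie in $X^0$, and $a_\pm\in B_\pm$
must have a $T$-component $t$ with $t^2$ regular. For the regular strand take
$x=(t^{-1},a_-)$, respectively $y'=(a_+^{-1},t)$.

Now let $p_0\in X^0$. For general $a_+\in B_+$, the point $a_+p_0$ lies in $X^0$
and its flag lies in the open orbit $B_-f_+$. For $p$ near $p_0$ choose
$a_-(p)\in B_-$, holomorphic in $p$ and with a fixed general $T$-component, that
moves the flag of $a_+p$ to $f_+$. The resulting point is in $X^0$ because
$B_+\subset G^0$. Two applications of the claim give a standard family near
$p_0$.

The projectivizations glue canonically by Lemma \ref{schur}. Finally,
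$V\mapsto V\ot\C_\sigma$ takes standard families near $x$ to standard families
near $x\sigma$, so $\PP$ descends. \done

Twisting by $\C_\sigma$ does not change the action of $K_{2\mu}$. So these
elements act on any vector bundle whose projectivization is $\PP$.

\section{Geometry of the space of colors}

Define $\delta:G^0\to T$ by $g\in N_+\delta(g)N_-$. For each fundamental weight
$\omega_i$, the function $\delta_i=\omega_i(\delta)^{-1}$ extends to a regular
function on $G$ with a simple zero along $\overline{B_+s_iB_-}$. The
{\it winding} of a loop in $G^0$ is the class in $\Lambda$ of its image under
$\delta$.

\subsection{The 2-form}

Let $\la\,,\ra$ be the invariant form on $\g$ with
$\la\alpha^\vee,\alpha^\vee\ra=2$ for long roots $\alpha$. For $G$-valued maps
$a,b$ put $(a|b)=\frac12\la a^{-1}da\wedge db\,b^{-1}\ra$. This is a group
2-cocycle. Following \cite{Se}, we use the corresponding central extension by
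2-forms:
\[
[a][b]=[ab]+(a|b),\qquad [a]^{-1}=[a^{-1}].
\]
If $a,b$ both take values in $B_+$, or both in $B_-$, with $T$-components
$a_0,b_0$, then
\begin{equation}\label{borel}
\begin{gathered}
(a|b)=\tfrac12\la d\log a_0\wedge d\log b_0\ra,\\
[a][b][a]^{-1}=[aba^{-1}]+\la d\log a_0\wedge d\log b_0\ra .
\end{gathered}
\end{equation}
Define a holomorphic 2-form $\omega$ on $\hat\Col$ by
\[
[h][b][h]^{-1}=[x_+][x_-]^{-1}+\omega .
\]
It is $\Gamma$-invariant, so it is a form on $\hat X^0$. It is a version of the
symplectic form on dressing orbits \cite{AM}.

\begin{lemma}\label{form}
\begin{enumerate}
\item The form $\omega$ is closed.
\item On $\hat\Col_2$ we have $\omega_x+\omega_y=\omega_{y'}+\omega_{x'}$.
\item For variable $a\in B_+$ and $t\in T$,
\[
\omega(pa)=\omega(p)+\la d\log a_0\wedge dm\ra,\quad
\omega(tp)=\omega(p)+\la d\log t\wedge d\log\delta(g)\ra .
\]
\end{enumerate}
\end{lemma}

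Proof. The Cartan 3-form $\eta$ satisfies $\eta(ab)=\eta(a)+\eta(b)-d(a|b)$ and
vanishes on $B_\pm$. This gives 1, and 3 follows from (\ref{borel}).

For 2 put $H=[h][b][h]^{-1}$. Then $H_{y'}=[x_-]H_y[x_-]^{-1}$ and
$H_x=[y'_+]H_{x'}[y'_+]^{-1}$. Therefore
\begin{align*}
[x_+][y_+][y_-]^{-1}[x_-]^{-1}&=H_xH_{y'}-\omega_x-\omega_y,\\
[y'_+][x'_+][x'_-]^{-1}[y'_-]^{-1}&=H_xH_{y'}-\omega_{x'}-\omega_{y'} .
\end{align*}
By (\ref{borel}), $(x_+|y_+)=(x_-|y_-)$ and $(y'_+|x'_+)=(y'_-|x'_-)$. So both
left sides equal $[x_+y_+][x_-y_-]^{-1}$. \done

\subsection{Loops}

Let
\[
\Q=\{(v_-,v_+)\in N_-\times N_+\mid v_-^{-1}v_+\in G^0\}.
\]
The condition says that the flags $v_-f_+$ and $v_+f_-$ are opposite.

Let $\hat X^{00}\subset\hat X^0$ be the open set where $h\in B_-B_+$. On it write
$h=v_-a$ with $a\in B_+$, and $gf_-=v_+f_-$. For fixed $h$ and $m$, the map
$v\mapsto gf_-$ is an isomorphism from $N_+$ to the set of flags opposite to $f$.
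So $m,a,v_\pm$ are coordinates. Since $v_-^{-1}gv_-\in e^mN_+$, we get
\begin{equation}\label{chart}
\hat X^{00}\cong\tg\times B_+\times\Q,\qquad
\delta(g)=e^m\,\delta(v_-^{-1}v_+)^{-1}.
\end{equation}

We use repeatedly that the complement of a proper analytic subset of a connected
manifold is connected, and that its inclusion is surjective on $\pi_1$.

\begin{lemma}\label{loops}
\begin{enumerate}
\item The winding of $g$ gives $\pi_1(\hat X^0)\cong\Lambda$.
\item The windings of $g_1,g_2,g_1g_2$ give $\pi_1(\hat X_2)\cong\Lambda^3$.
\item The windings of the elements (\ref{seven}) give a surjection
$\pi_1(\hat X_3)\to\Lambda^7$.
\end{enumerate}
In particular $\hat\Col$, $\hat\Col_2$ and $\hat\Col_3$ are connected.
\end{lemma}

Proof. 1. On the open part of $\Q$ where $v_-f_+$ is opposite to $f_+$, write
$v_-f_+=v_1f_-$ and $v_+=v_1v_2$ with $v_1,v_2\in N_+$. This identifies that part
with the square of $N_+\cap B_-w_0B_-$, which contains an open algebraic torus
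\cite{FZ}. So $\pi_1(\Q)$ is abelian. As $\Q$ is the complement in affine space
of the $r$ irreducible hypersurfaces $\delta_i(v_-^{-1}v_+)=0$, the winding gives
$\pi_1(\Q)\cong\Lambda$. Loops in the factor $B_+$ of (\ref{chart}) contract in
the subset $\{m=0,\ v=1\}\cong G$ of $\hat X^0$. This proves 1.

2. The pair of flags $(g_1^{-1}f_+,g_2f_-)$ defines a map $\hat X_2\to\Q$. It has
a section, with $g_1=v_-^{-1}$, $g_2=v_+$, $m_1=m_2=0$ and constant $h_1,h_2$.
The first flag is an $N_+$-equivariant function of $p_1$, and the second is an
$N_-$-equivariant function of $p_2$. Consider the open set $\Q'$ where the first
flag is opposite to $f_+$ and the second to $f_-$. By equivariance the preimage
of $\Q'$ is a product $\Phi_1\times\Phi_2\times\Q'$, where $\Phi_j$ is a fiber of
the $j$-th flag map. Thus $\pi_1(\hat X_2)$ is generated by the images of
$\pi_1(\Phi_1)$ and $\pi_1(\Phi_2)$ and by the image of $\pi_1(\Q)$ under the
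section.

The inclusion of $\Phi_1$ can be deformed into $\hat X^0\times\{(1,0,1)\}$, by
moving $p_2$ through points for which $g_2f_-$ is opposite to $f_+$ and to the
fixed flag $g_1^{-1}f_+$. By 1, the image of $\pi_1(\Phi_1)$ is then abelian with
at most $r$ generators. By the product decomposition it is central. The same
holds for $\Phi_2$. So $\pi_1(\hat X_2)$ is abelian with at most $3r$ generators.
Loops with $g_2=1$, loops with $g_1=1$ and loops in the section have arbitrary
windings of the form $(w,0,w)$, $(0,w,w)$ and $(0,0,w)$. Hence the map to
$\Lambda^3$ is surjective, and so bijective.

3. The $7r$ hypersurfaces $\delta_i(u)=0$ in $G^3$, with $u$ in (\ref{seven}),
are reduced, irreducible and distinct. At a general point of each, all $g_j$ are
regular semisimple. To see this, note that a component of the locus of elements
that are not regular semisimple is stable under conjugation. It therefore meets
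$B_+\subset G^0$, and cannot be $\{\delta_i=0\}$. Near such a general point
$\hat X^3\to G^3$ has a local section. A small circle around the hypersurface
thus lifts to a loop along which one of the $7r$ functions winds once and the
others do not wind. \done

\subsection{Surfaces}

The adjoint torus acts on $\hat X^0$ by $p\mapsto tpt^{-1}$. Moving a loop by a
circle subgroup gives a map of the 2-torus, which we call a {\it swept torus}.
Using the right action of $T$ instead, we get a {\it vertical torus}. Both are
killed by $\delta_*:H_2(\hat X^0)\to H_2(T)=\bigwedge^2\Lambda$.

\begin{lemma}\label{surf}
A character of $H_2(\hat X^0,\Z)$ that is trivial on swept and vertical tori
factors through $\delta_*$.
\end{lemma}

Proof. Each component of $\hat X^0\setminus\hat X^{00}$ is the divisor of a
principal minor of $h$, so it has zero intersection number with every 2-cycle.
Hence $H_2(\hat X^{00})\to H_2(\hat X^0)$ is onto. By (\ref{chart}),
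$H_2(\hat X^{00})$ is generated by vertical tori and $H_2(\Q)$.

Let $S_i\subset N_-\times N_+$ be the smooth hypersurface where
$v_-^{-1}v_+\in B_+s_iB_-$. The complement of $\Q\cup\bigcup S_i$ in affine space
has codimension at least 2. By the Gysin sequence, $H_2(\Q)$ is generated by
tubes over loops in the $S_i$.

Define $t:S_i\to T$ by $v_-^{-1}v_+\in N_+t\dot s_iN_-$. We claim that $t$ is
injective on $H_1$. Multiplication identifies $T\times S_i$ with the complement
in $B_+s_iB_-$ of the hypersurfaces cut out by $\overline{B_-s_jB_+}$,
$j=1,\dots,r$. Each of these is irreducible or empty, because
$g\mapsto(gf_-,gf_+)$ makes it a $T$-bundle over an open subset of the product of
a Schubert cell and a Schubert variety. A class in $H_1(S_i)$ killed by $t$
vanishes in $B_+s_iB_-$, so it is a combination of meridians of these
hypersurfaces. The principal minors defining them equal 1 on $N_-N_+$, so all
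coefficients are zero. This proves the claim.

For $j\neq i$ choose a point with $v_-^{-1}v_+\in B_+s_is_jB_-$. There
$\delta_i,\delta_j$ vanish and have independent differentials, and the other
$\delta_k$ do not vanish. Let $\tau_{ij}$ be a small torus on which $|\delta_i|$
and $|\delta_j|$ are constant, and take $\tau_{ji}=\tau_{ij}$. It is the tube
over a loop in $S_i$ whose image under $t$ is $\pm\alpha_j^\vee$ modulo
$\Z\alpha_i^\vee$. An orbit in $S_i$ of the fundamental coweight $\omega_i^\vee$
has image $\omega_i^\vee-s_i\omega_i^\vee=\alpha_i^\vee$, and the tube over it is
a swept torus. By the claim, these loops generate $H_1(S_i)$.

So $H_2(\hat X^0)$ is generated by swept tori, vertical tori and the $\tau_{ij}$
with $i<j$. The classes $\delta_*\tau_{ij}=\pm\alpha_i^\vee\wedge\alpha_j^\vee$
form a basis of $\bigwedge^2\Lambda$, and the lemma follows. \done

\section{Holonomy $R$-matrices}

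\subsection{The bundle of representations}

Fix an integer $\kappa$ with $\e^{2d_0\kappa}=e^{2\pi i/\ell}$, and put
\[
\Omega=\frac{\kappa}{2\pi i\,\ell}\,\omega .
\]

\begin{prop}\label{bundle}
There is a standard family $V$ over all of $\hat\Col$ together with a holomorphic
connection on $\det V$ of curvature $n\Omega$.
\end{prop}

Proof. On open subsets of $\hat X^0$ consider holomorphic vector bundles $V$ with
an identification $\PP(V)=\PP$ and a holomorphic connection on $\det V$ of
curvature $n\Omega$. They exist locally because $\Omega$ is closed. Any two
differ by a flat line bundle, so they are locally isomorphic, uniquely up to a
constant. The obstruction to gluing them is therefore a class
\[
\gamma\in H^2(\hat X^0,\C^*)=\mathrm{Hom}(H_2(\hat X^0),\C^*).
\]
We must show that its pullback to $\hat\Col$ is trivial.

Let a closed oriented surface $\Sigma$ map to $\hat X^0$. Over $\Sigma$ we have
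$\PP=\PP(\mathcal W)$ for a smooth vector bundle $\mathcal W$. Choose a
connection on $\det\mathcal W$, with curvature $\Theta$. Each local $V$ is the
tensor product of $\mathcal W$ with a line bundle of curvature $\Omega-\Theta/n$.
Hence, with a suitable sign convention for $\gamma$,
\begin{equation}\label{gamma}
\gamma(\Sigma)=\exp\int_\Sigma(\Omega-\Theta/n).
\end{equation}

On a vertical torus $\PP$ is pulled back from a circle. Also $\int\Omega=0$ by
Lemma \ref{form}, since $m$ is single valued. So $\gamma=1$ there.

Consider the torus swept from a loop by $e^{2\pi i\theta\xi}$,
$0\leq\theta\leq1$, where $\xi\in\tg$ is a coweight. By Lemma \ref{form}, on this
torus
\begin{equation}\label{swept}
\Omega=\frac\kappa\ell\,d\theta\wedge\la\xi,\,d\log\delta-dm\ra .
\end{equation}
Twisting a module by the automorphism $E_j\mapsto\alpha_j(t)E_j$,
$F_j\mapsto\alpha_j(t)^{-1}F_j$ replaces $x$ by $t^{-\ell}xt^\ell$ and does not
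change the action of $Z_1$. So we may choose $\mathcal W$ over the loop and extend
it in $\theta$ by twisting with $t=e^{-2\pi i\theta\xi/\ell}$.

Let $\nu=\kappa\la\xi,\cdot\ra\in P$. Then
$(\nu,\alpha_j)=\kappa d_0\,\alpha_j(\xi)$. By the choice of $\kappa$, the
automorphism at $\theta=1$ is $a\mapsto K_{2\nu}^{-1}aK_{2\nu}$. Thus sections of
$\mathcal W$ over the torus are given by the gluing condition
$K_{2\nu}\,s|_{\theta=1}=s|_{\theta=0}$, and $d+\theta\,d\log\det K_{2\nu}$ is a
connection on $\det\mathcal W$. Since $K_{2\nu}^\ell$ is the scalar
$\nu(\delta)$, its curvature is
\[
\Theta=\frac{n\kappa}\ell\,d\theta\wedge\la\xi,\,d\log\delta\ra .
\]
Comparison with (\ref{swept}) gives $\gamma=1$ on swept tori. By Lemma
\ref{surf}, $\gamma=\bar\gamma\circ\delta_*$ for a character $\bar\gamma$ of
$\bigwedge^2\Lambda$.

Over $\hat\Col_2$ we have $\PP(V_x\ot V_y)\cong\PP(V_{y'}\ot V_{x'})$, by
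Proposition \ref{iso} and Lemma \ref{schur}. Together with Lemma \ref{form} and
(\ref{gamma}), this gives $\gamma_x\gamma_y=\gamma_{y'}\gamma_{x'}$ for the four
pullbacks of $\gamma$.

Let $w,w'\in2\Lambda$. By Lemma \ref{loops} there are loops in $\hat\Col_2$ along
which $(g_1,g_2,g_1g_2)$ has windings $(w,0,0)$ and $(0,0,w')$. They commute, so
they span a torus. On it the colors $x,y,y',x'$ have the pairs of windings
\[
(w,0),\qquad(-w,w'),\qquad(0,0),\qquad(0,w').
\]
Hence $\bar\gamma(w\wedge w')=1$. On $\hat\Col$ the map $\delta$ is a square, so
$\delta_*H_2(\hat\Col)\subset\bigwedge^2(2\Lambda)$. Therefore $\gamma$ is
trivial on $\hat\Col$. \done

\subsection{The holonomy Yang-Baxter equation}

\begin{thm}\label{main}
There are a standard family $V$ over all of $\Col$ and isomorphisms
\[
c:V_x\ot V_y\to V_{y'}\ot V_{x'},
\]
holomorphic on all of $\Col_2$, with the following properties.
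\begin{enumerate}
\item $c\,a=\R(a)\,c$ for $a\in\U_x\ot\U_y$. In particular $c$ is $\U$-linear.
\item At every point of $\Col_3$,
\begin{equation}\label{YB}
(c\ot1)(1\ot c)(c\ot1)=(1\ot c)(c\ot1)(1\ot c),
\end{equation}
where each factor is evaluated at its own crossing.
\item Over the trivial colors $V$ is the constant family $\St$. If both ends of
one strand have trivial colors, then $c=R^{-1}\mathsf P$.
\end{enumerate}
\end{thm}

Equation (\ref{YB}) is the holonomy Yang-Baxter equation of \cite{KR1,KR2} for
the operators $\mathsf Pc$.

\medskip
Proof. We first work with framed colors and the family $V$ of Proposition
\ref{bundle}. By Lemma \ref{schur}, the maps satisfying 1 form a line bundle
$\mathcal N$ over $\hat\Col_2$. The determinant identifies $\mathcal N^{n^2}$ with
\[
\big(\det V_{y'}\ot\det V_{x'}\ot\det V_x^{-1}\ot\det V_y^{-1}\big)^n .
\]
So $\mathcal N$ has a connection for which $c$ is horizontal exactly when
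$\det c$ is. It is flat by Lemma \ref{form}. By Lemma \ref{loops}, its monodromy
along a loop has the form
\[
\chi_1(w_x)\,\chi_2(w_y)\,\chi_3(w_{y'}-w_y),
\]
where $w_x,w_y,w_{y'}\in2\Lambda$ are the windings of the colors and the $\chi_j$
are characters. We show that they are trivial.

{\it The characters $\chi_1$ and $\chi_2$.} The trivial framed colors form a copy
of $G$, on which $\omega=0$. Since $G$ is simply connected, we can identify $V$
there with the constant family $\St$ with the trivial connection.

On the locus where $y,y'$ are trivial and $x'=x$, the map $R^{-1}\mathsf P$ is
defined and equals $L^-\mathsf P$ for $Y=\St$. It satisfies 1, because it does so
over $A$ for the entries of the matrices in (\ref{RLL}). The matrix $L^-$ is
triangular and the weights of $\St$ sum to zero, so $\det L^-=1$ on $\St\ot V_x$.
Thus $R^{-1}\mathsf P$ is a horizontal section over this locus, and $\chi_1=1$.
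In the same way $(L^+)^{-1}$ gives a horizontal section where $x,x'$ are trivial,
and $\chi_2=1$.

{\it The character $\chi_3$.} Substitute local horizontal sections into the two
sides of (\ref{YB}). By Proposition \ref{iso} and Lemma \ref{schur} the results
are proportional. Both have horizontal determinant, so their ratio is locally
constant. Therefore, along any loop in $\hat\Col_3$, the product of the three
monodromies on the left equals that on the right.

By Lemma \ref{loops} there is a loop along which $g_2$ has a given winding
$w\in2\Lambda$ and the other elements (\ref{seven}) have none. The region
carrying $g_2$ occurs only on the left side. It lies above the first crossing,
to the left of the second and below the third. The values of $w_{y'}-w_y$ at
these crossings are $w$, $-w$ and $w$. Hence $\chi_3(w)=1$.

{\it The equation.} So $\mathcal N$ has a global horizontal section $c$.
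Normalize it to be $R^{-1}\mathsf P$ where all four colors are trivial. The two
loci considered above are connected, so 3 holds. The ratio of the two sides of
(\ref{YB}) is constant on the connected manifold $\hat\Col_3$. At trivial colors
it is 1, by the ordinary Yang-Baxter equation for $\St$.

{\it Descent to $\Col$.} Over $\hat\Col\times B_+$ consider the line bundle of
intertwiners $V_x\to V_{xa}$, where $a$ acts on the framing. As before it has a
connection. By Lemma \ref{form} its curvature is
$\frac\kappa{2\pi i\ell}\la d\log a_0\wedge dm\ra$. Add to this connection the
1-form
\[
\zeta=\frac\kappa{2\pi i\,\ell}\,\la m,\,d\log a_0\ra .
\]
The result is flat. It has no monodromy along $\hat\Col\times\{1\}$, and none
along $\{x\}\times B_+$ for trivial $x$. So there is a unique horizontal section
$\iota(x,a)$ with $\iota(x,1)=\mathrm{id}$.

The form $\zeta$ is additive in $a$. Hence $\iota(xa,a')\iota(x,a)$ and
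$\iota(x,aa')$ are horizontal for the same connection. They agree at $a=a'=1$,
so they are equal. Thus $V$ is $B_+$-equivariant and descends to $\Col$. Over
trivial colors $\iota$ is the identity of $\St$.

Finally, a change of framing of one strand of a crossing multiplies the framings
of its two ends by the same $a$, and the two ends have the same $m$. So the two
forms $\zeta$ cancel, and the transform of $c$ by $\iota$ is horizontal on
$\hat\Col_2\times B_+$. It equals $c$ at $a=1$, hence everywhere. So $c$ descends
to $\Col_2$. \done

The formal solution of \cite{KR2} acts in a fixed vector space. This cannot be
achieved globally, even over one generic symplectic leaf.

\begin{prop}\label{nogo}
Let $e^m$ be regular and let $\Col_m$ be the variety of colors with this $m$. A
continuous bundle of $n$-dimensional $\U$-modules over $\Col_m$ with central
characters $(x,e^{m/\ell})$ is not topologically isomorphic to any algebraic
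vector bundle. In particular it is not trivial.
\end{prop}

Proof. All these colors are regular, so the projectivization of the bundle is
$\PP$. Let $\alpha_i$ be long. By (\ref{chart}), $\Col_m$ contains a loop of
winding $2\alpha_i^\vee$. Sweep it by $\xi=\omega_i^\vee$. The computation of
$\Theta$ above shows that the degree of the bundle on this torus is
$\pm2n\kappa/\ell$ modulo $n$, and so is not zero. An algebraic bundle has degree
zero there, because the torus factors through the action map
$\C^*\times\Col_m\to\Col_m$ and
$\mathrm{Pic}(\C^*\times\Col_m)=\mathrm{Pic}(\Col_m)$. \done

\section{Invariants of tangles}

\subsection{Duality}

Conjugation by the group-like element $\varpi=K_{2(\ell-1)\rho}$ is the square of
the antipode. So $\varpi$ makes the category of finite-dimensional $\U$-modules
pivotal. The partial traces are $\ptr_R(a)=\tr_2((1\ot\varpi)a)$ and
$\ptr_L(a)=\tr_1((\varpi^{-1}\ot1)a)$.

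Geer and Patureau-Mirand \cite{GP} proved that the category of modules that are
semisimple over $Z_0$ has a nonzero two-sided modified trace on its projective
objects. (They use the opposite coproduct and $\e=e^{2\pi i/\ell}$. The other
primitive roots follow by applying an automorphism of $\C$.) We need only the
following consequence for simple projective modules. If $V'$ is $\St$, or $V_x$
with $I(x)$ regular semisimple, then
\begin{equation}\label{ambi}
\ptr_L(a)=\ptr_R(a)\qquad\mbox{for all }a\in\mathrm{End}_\U(V'\ot V').
\end{equation}

For $Y=\St$, the matrix $M$ is an endomorphism of the $\U$-module $\St\ot V_x$,
and its corner entry is $\varpi^{-1}$. For $a\in\mathrm{End}_\U(V_x)$ the
operator $\ptr_R(M(1\ot a))$ is scalar by Schur's lemma. Its corner entry gives
\begin{equation}\label{hopf}
\ptr_R\big(M(1\ot a)\big)=\tr(a)\,\mathrm{id}_\St .
\end{equation}

\begin{lemma}\label{side}
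At every crossing, the map $V_{y'}^*\ot V_x\to V_{x'}\ot V_y^*$ obtained by
rotating $c$ is inverse to the map in the opposite direction obtained by rotating
$c^{-1}$. The same holds for the two maps between $V_x^*\ot V_{y'}$ and
$V_y\ot V_{x'}^*$.
\end{lemma}

Proof. By continuity we may assume that the colors are regular. Attach $L^-$ to
the strand $x,x'$ and $L^+$ to the strand $y,y'$, or attach the same matrix
$L^\pm$ to both strands. By (\ref{RLL}), $c$ intertwines the resulting ordered
products. So do the duality maps, since they are $\U$-linear. Hence the composite
endomorphism of $V_{y'}^*\ot V_x$ commutes with the entries of $L_1^+L_2^+$,
$L_1^-L_2^-$ and $L_1^+L_2^-$. These entries generate the full matrix algebra, as
in the proof of Proposition \ref{iso}. So the composite is a scalar $\lambda$.
Since $c$ commutes with $\varpi\ot\varpi$, this can be rewritten as
\[
\ptr_R\big(c(a\ot1)c^{-1}\big)=\lambda\tr(\varpi a)\,\mathrm{id}
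\qquad\mbox{for all linear }a:V_x\to V_x .
\]
Take for $a$ the corner entry $\varpi^{-1}$ of $M$, with $Y=\St$. By (\ref{RM})
and (\ref{hopf}), the left side is the corner entry of
$L^+\cdot n\cdot(L^+)^{-1}$, which is $n$. The right side is $\lambda n$. So
$\lambda=1$. The second statement follows in the same way from the second
identity in (\ref{RM}). \done

\subsection{Gauge invariance}

Let $D$ be a diagram with an admissible $X$-coloring and chosen lifts. Assign
$V_x$ to an edge of color $x$. Assign $c$ to a crossing whose overpass comes from
the lower right, and $c^{-1}$ to the opposite crossing. The pivotal structure
then gives a $\U$-linear map $\mathcal F(D)$, invariant under planar isotopy. By
Theorem \ref{main} and Lemma \ref{side}, it is invariant under all second
Reidemeister moves and under the braid-like third move, provided that the diagrams
are admissible and the lifts agree outside the move.

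From now on $D$ has one open upward strand, whose two ends carry the same point
of $X$, and any number of closed components. Put
\[
J(D)=\frac1n\tr\mathcal F(D).
\]
If the open strand is regular, then $\mathcal F(D)=J(D)\,\mathrm{id}$.

\begin{lemma}\label{gauge}
The number $J(D)$ does not depend on the lifts. If $h\in G$ and the coloring $hD$
is also admissible, then $J(hD)=J(D)$.
\end{lemma}

Proof. First let $h\in B_+$, and choose any lifts for $D$ and for $hD$. Choose a
color $y'$ with $y'_+=h^{-1}$. Place a new upward strand to the right of $D$, and
pull it over $D$ to the left, where it has color $y'$.

During this motion each region of $D$, with element $u$, is divided between the
two sides of the new strand. Its left part carries $u$. Its right part carries
\[
uI(y')=y'_+(huh^{-1})(y'_-)^{-1}\in G^0 .
\]
On the left use the lift chosen for $D$. On the right use $y'$ times the lift
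chosen for $hD$. Then the edges on the right have the colors of $hD$. Cut $D$ into
upward crossings, cups and caps, and pass these pieces one at a time by Theorem
\ref{main} and Lemma \ref{side}. We obtain
\[
c\,(\mathcal F(D)\ot1)=(1\ot\mathcal F(hD))\,c .
\]
Taking traces gives $J(D)=J(hD)$. The case $h=1$ proves independence of the lifts.

For $h\in B_-$ pull the strand under $D$ instead, with $y'_-=h^{-1}$. The right
parts of the regions then carry $I(y')u=y'_+(huh^{-1})(y'_-)^{-1}$, and the
argument is the same.

The set of $h\in G$ for which $hD$ is admissible is Zariski open, hence connected.
On it $J(hD)$ is holomorphic, and its derivatives along the Lie algebras of $B_+$
and $B_-$ vanish. So it is constant. \done

\begin{lemma}\label{curl}
A left curl and a right curl of the same sign act on $V_x$ by the same scalar,
which depends only on $m$.
\end{lemma}

Proof. A curl acts by a scalar at regular colors, and so at all colors by
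continuity. By Lemma \ref{gauge} the scalar depends only on the $G$-orbit of
$p_x$. If $e^m$ is regular, this orbit contains $(e^m,f_+,m)$. At that point
choose all lifts to be powers of $(e^{m/2},e^{-m/2})$. Then the four edges of the
crossing have the same color, and the two curls are $\ptr_L(c^{\pm1})$ and
$\ptr_R(c^{\pm1})$. They agree by (\ref{ambi}), and their common value is
holomorphic in $m\in\tg$. The general case follows by continuity. \done

\subsection{Invariants of links}

Let $L\subset S^3$ be a framed oriented link. A {\it decorated flat connection}
$\phi$ is a homomorphism $\pi_1(S^3\setminus L)\to G$ with two choices for each
component: a flag fixed by the peripheral subgroup, and a logarithm $m$ of the
eigenvalues of the meridian on this flag. By the Wirtinger presentation, this is
the same as an $X$-coloring of a diagram. Every flat connection has a decoration,
because two commuting elements of the simply connected group $G$ lie in a common
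Borel subgroup.

Every conjugacy class meets $G^0$. So any finite collection of colored diagrams
becomes admissible after conjugation by a general element of $G$. Cut a component
$K$ of $L$, choose a diagram $D$ and an admissible gauge, and put
$J(L,K,\phi)=J(D)$. Write
\[
S(m)=\mathrm{ch}_\St(e^{m/\ell})
=\prod_{\alpha\in\Delta_+}\frac{\sinh(\alpha(m)/2)}{\sinh(\alpha(m)/2\ell)} .
\]

\begin{thm}\label{links}
\begin{enumerate}
\item The complex number $J(L,K,\phi)$ is defined for every decorated flat
connection. It depends only on the class of $(L,K,\phi)$ under isotopy and gauge
transformations, and it is holomorphic in $\phi$.
\item For components $K_1,K_2$ with logarithms $m_1,m_2$,
\[
S(m_2)\,J(L,K_1,\phi)=S(m_1)\,J(L,K_2,\phi).
\]
So $J(L,K,\phi)/S(m_K)$ is the same for all $K$ with $S(m_K)\neq0$.
\item For the trivial connection with all $m=0$, the number $J$ is the
Reshetikhin-Turaev invariant of the cut link colored by $\St$.
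\end{enumerate}
\end{thm}

Proof. 1. Any two cuts of $K$ give isotopic framed tangles, and the isotopy can be
chosen to carry one connection to a conjugate of the other. Their diagrams are
related by a finite sequence of planar isotopies, second Reidemeister moves,
braid-like third moves, and moves carrying a curl to the other side of its strand
(see \cite[Section 2]{BGPR}). Choose a gauge in which all diagrams of the sequence
are admissible. Choose all lifts by one set-theoretic section of $I$ that takes 1
to 1. By Lemma \ref{gauge} these choices do not affect $J$. Each move now
preserves $\mathcal F$, the last kind by Lemma \ref{curl}. Near a given $\phi$ we
can keep the gauge fixed and vary the lifts holomorphically, so $J$ is
holomorphic.

2. We adapt an argument of \cite{GPT}. For $j=1,2$ add a small unknot $C_j$
linking $K_j$ positively. Give it the point $(1,f,0)$, where $f$ is the flag of
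$K_j$, and call the new link $L'$. Cutting both $C_1$ and $C_2$ gives an
endomorphism of $\St\ot\St$. By (\ref{ambi}) and part 1,
$J(L',C_1,\phi)=J(L',C_2,\phi)$.

By Theorem \ref{main}, each clasp acts by the matrix $M$ of $\St$. If $C_1$ is
cut, the closed circle $C_2$ acts by $z_\St=S(m_2)$. Then (\ref{hopf}) gives
$J(L',C_1,\phi)=n\,S(m_2)\,J(L,K_1,\phi)$. The same holds with the indices
exchanged.

3. This follows from part 3 of Theorem \ref{main}. \done

For $SL_2$, part 3 gives the $\ell$-colored Jones polynomial at the root of 1,
which was identified with Kashaev's invariant in \cite{MM}.

\section{Conclusion}

Holonomy $R$-matrices exist for every simple Lie algebra on the entire space of
crossings, and they satisfy the Yang-Baxter equation with no scalar factor.
Unipotent and non-regular meridians are included. The link invariants are
therefore defined, for example, for a lift of the holonomy of a complete
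hyperbolic structure composed with any homomorphism $SL_2\to G$.

Several questions remain open. We have not treated even $\ell$, or $\ell$
divisible by 3 in type $G_2$. For $SL_2$, even orders are covered by \cite{MR,M}.
Our $R$-matrices are determined by linear equations and by parallel transport of
a determinant, and we have no closed formula for them. We expect that for $SL_2$
the invariant $J$ agrees with that of \cite{M} up to normalization, but we have
not proved this.

A surgery formula involves sums of link invariants, so it requires invariants
without phase ambiguity. Theorem \ref{links} supplies these for every $G$. The
next step towards invariants of closed 3-manifolds with flat $G$-connections is to
study their behavior under handle slides.

\end{document}
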